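# The exact rate of the Sinkhorn estimator of optimal transport maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The entropic map, computed from two samples by Sinkhorn's algorithm, is a standard estimator of the Brenier map. Whether it is minimax optimal for smooth maps has been open since the analysis of Pooladian and Niles-Weed. We determine its worst-case risk up to constants on convex domains in dimension $d\ge3$. For $C^\alpha$ maps and $C^{\alpha-1}$ densities, it is minimax optimal exactly when $\alpha\le3/2$. Beyond that threshold its squared error saturates at $n^{-3/(d+1)}$. Away from the boundary it is optimal up to $\alpha=2$. Combining the forward and backward entropic maps gives the exact minimax rate for all $\alpha\le2$, with no smoothness of the densities.

## 1. Problem and results

### Setting

Fix $d\ge3$, $M\ge2$, and a compact convex set $\Omega\subset\mathbb R^d$ of volume one. For $\alpha\in[1,2]$ and $\beta\in[0,1]$, let $\mathcal P(\alpha,\beta)$ be the following class of pairs $(\mu,T)$. The probability measure $\mu$ has a density $\rho$ on $\Omega$, $T=\nabla\varphi$ with $\varphi\in C^2(\Omega)$, and, writing $H=\nabla^2\varphi$,
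$$
\begin{gathered}
M^{-1}\le\rho\le M,\qquad M^{-1}I\preceq H\preceq MI,\\
|\rho(x)-\rho(z)|\le M|x-z|^\beta,\qquad \|H(x)-H(z)\|\le M|x-z|^{\alpha-1}.
\end{gathered}
$$
The Hölder conditions are vacuous for $\beta=0$ and $\alpha=1$, respectively. The map $T$ is the Brenier map from $\mu$ to $\nu=T_\#\mu$. The support of $\nu$ need not be convex.

We observe independent samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$. For $\varepsilon\in(0,1]$, the entropic optimal plan is the matrix $n^{-2}e^{(X_i\cdot Y_j-u_i-v_j)/\varepsilon}$ whose row and column sums are $1/n$. The forward and backward entropic maps are
$$
\hat T_\varepsilon(x)=\frac{\sum_jY_j\,e^{(x\cdot Y_j-v_j)/\varepsilon}}{\sum_je^{(x\cdot Y_j-v_j)/\varepsilon}},\qquad
\hat S_\varepsilon(y)=\frac{\sum_iX_i\,e^{(X_i\cdot y-u_i)/\varepsilon}}{\sum_ie^{(X_i\cdot y-u_i)/\varepsilon}}.
$$
With $\delta(x)=\operatorname{dist}(x,\partial\Omega)$ and $p\in\{0,1\}$, put
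$$
\mathcal R_p(U)=\mathbb E\int\delta^p\,|U-T|^2\,d\mu,\qquad \tau_n(s)=n^{-2s/(2s-2+d)}.
$$
Thus $\mathcal R_0$ is the usual out-of-sample risk, and $\mathcal R_1$ controls the risk on every interior compact set.

### Previous results

Hütter and Rigollet [8] showed that the minimax rate for $C^\alpha$ maps is $\tau_n(\alpha)$ up to logarithmic factors; see also [4]. Plug-in estimators built on unregularized transport attain this rate [11, 2]. For $\alpha>1$, those results require smooth densities.

The estimator $\hat T_\varepsilon$ goes back to Seguy et al. [18]. The best risk bound for smooth maps that I know of is due to Pooladian and Niles-Weed [17]:
$$
\mathcal R_0(\hat T_\varepsilon)\lesssim n^{-\frac{\bar\alpha+1}{2(d+\bar\alpha+1)}}\log n,\qquad \bar\alpha=\min(\alpha,3).
$$
It assumes $T^{-1}\in C^\alpha$ with $\alpha>1$ and a finite integrated Fisher information. At best it gives $n^{-2/(d+4)}\log n$, and its exponent misses the minimax exponent by a factor of about two even for $\alpha$ near one. Minimax optimality is known for discrete targets [16], but has remained unknown for smooth maps; see [2, §6].

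More recently, Mordant [12] obtained a pointwise central limit theorem with variance of order $1/(n\varepsilon^{d/2-1})$, for $C^4$ densities and under further regularity conditions. González-Sanz, Nutz and Stromme [7] bound the squared error of the entropic potentials by $\varepsilon^{-7d-4}/n$ for general Lipschitz costs.

### New results

Constants depend only on $d,\Omega,M,\alpha,\beta$, and $n$ is sufficiently large in terms of these.

**Theorem 1.** Let $p\in\{0,1\}$ and $s=\min\{\alpha,\ 1+\beta,\ (3+p)/2\}$. Then
$$
\inf_{0<\varepsilon\le1}\ \sup_{\mathcal P(\alpha,\beta)}\mathcal R_p(\hat T_\varepsilon)\asymp\tau_n(s),
$$
and $\varepsilon=n^{-2/(2s-2+d)}$ attains this rate. There is a constant $C_0$ such that, whenever $n\varepsilon^{d/2}\ge C_0\log n$,
$$
\sup_{\mathcal P(\alpha,\beta)}\mathcal R_p(\hat T_\varepsilon)\lesssim\varepsilon^s+\frac1{n\varepsilon^{d/2-1}}.\tag{1}
$$
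Even when $\mu=\nu$ is uniform, $\mathcal R_p(\hat T_\varepsilon)\gtrsim n^{-(3+p)/(d+1+p)}$ for every $\varepsilon\in(0,1]$.

Already for Lipschitz maps the rate is $n^{-2/d}$, which is faster than the bound of [17] at any smoothness.

The restrictions $1+\beta$ and $3/2$ can be removed by post-processing the same Sinkhorn output. Fix a large constant $L$. For a vector field $U$, take the linear part of its least-squares affine fit on $\Omega\cap B(x,L\sqrt\varepsilon)$. Let $A_U(x)$ be the Frobenius projection of that matrix onto $\{A=A^\top:M^{-1}I\preceq A\preceq MI\}$. Put $U_0=\hat T_\varepsilon$, and let $U_{k+1}(x)$ be the unique solution $y$ of
$$
y+A_{U_k}(x)\big(\hat S_\varepsilon(y)-x\big)=\hat T_\varepsilon(x).\tag{2}
$$
Set $\tilde T_\varepsilon=U_{\lceil\log_2n\rceil}$. This estimator uses knowledge of $\Omega$ and $M$.

**Theorem 2.** For $\alpha\in(1,2]$ and $\varepsilon=n^{-2/(2\alpha-2+d)}$,
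$$
\sup_{\mathcal P(\alpha,0)}\mathcal R_0(\tilde T_\varepsilon)\lesssim\tau_n(\alpha).
$$
For all $\alpha\in[1,2]$, $\beta\in[0,1]$ and $p\in\{0,1\}$, the minimax risk over $\mathcal P(\alpha,\beta)$ is of order exactly $\tau_n(\alpha)$.

Hence **the optimally tuned entropic map is minimax in $L^2(\mu)$ if and only if $\alpha\le\min(1+\beta,3/2)$.** Theorem 2 also removes the logarithmic factors of [8] for these classes.

### The idea

The starting point is the symmetrization used by González-Sanz and Nutz [6, §§5–6] (see also [5]) for quadratically regularized transport between known measures. After pulling back by $T$, both marginals equal $\mu$, and the antisymmetric part of the cost is of higher order. The symmetric part is governed by an operator $I+P$, with $P$ a local average, which is uniformly invertible. Those papers do not consider sampling, but the exponent $3/2$ in (1) agrees with the population bias conjectured in [6].

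Here the symmetric part supplies an exactly doubly stochastic kernel $K$. We repair its empirical marginals at small entropy cost, and deduce that $\hat T_\varepsilon$ is close to the kernel smoother $KT$. The backward map is governed by the same kernel, so the two biases cancel in (2).

## 2. Symmetrization

### Conventions

Write $h=\sqrt\varepsilon$ and $N=nh^d$. For functions, $\|\cdot\|$ is the $L^2(\mu)$ norm. By convexity, $\Omega\cap B(x,r)$ contains a ball of radius $cr$ whenever $x\in\Omega$ and $r\lesssim1$. Also $|\{\delta\le r\}|\lesssim r$.

The *cells at scale $r$* are the Voronoi cells in $\Omega$ of a maximal $r$-separated set. They have diameter at most $2r$ and mass $\asymp r^d$. Cells $Q$ are at scale $h$ unless stated otherwise, and $Q(x)$ is the cell containing $x$.

Let $\mathsf G$ denote any kernel of the form $Ch^{-d}e^{-c|x-z|^2/\varepsilon}$, with constants that may change. Thus $|x-z|^k\mathsf G\le h^k\mathsf G$. A kernel is *Gaussian* if it lies between two such kernels. Summing over cells shows that its row and column integrals are $\asymp1$ against any measure that gives every cell mass $\asymp h^d$.

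### Pulling back

The points $Z_j=T^{-1}(Y_j)$ form a second independent sample from $\mu$. Let $\mu_n,\mu_n'$ be the empirical measures of $(X_i)$ and $(Z_j)$. Define
$$
D(x,z)=\varphi(x)-\varphi(z)-T(z)\cdot(x-z),\qquad \bar D(x,z)=\tfrac12\big(D(x,z)+D(z,x)\big).
$$
By Taylor's formula, both $D(x,z)$ and $D(z,x)$ equal $\frac12(z-x)^\top H(x)(z-x)+O(|x-z|^{1+\alpha})$, and
$$
D\asymp|x-z|^2,\qquad |D-\bar D|\lesssim|x-z|^{1+\alpha}.\tag{3}
$$
The costs $D(x,z)$ and $-x\cdot T(z)$ differ by a function of $x$ plus a function of $z$. So the pulled-back entropic plan $\pi$ minimizes
$$
\int D\,d\gamma+\varepsilon\,\mathrm{KL}(\gamma\,|\,\mu_n\otimes\mu_n')
$$
over couplings $\gamma$ of $\mu_n$ and $\mu_n'$. For a positive function $V$, its conditional laws extend to all $x\in\Omega$ by
$$
\pi_x(dz)\propto e^{-D(x,z)/\varepsilon}V(z)\,\mu_n'(dz),\qquad\text{and}\qquad \hat T_\varepsilon(x)=\int T\,d\pi_x.\tag{4}
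$$

Put
$$
\Gamma(x,w,z)=D(x,z)-D(x,w)-D(w,z)=(w-x)\cdot(T(z)-T(w)).
$$
Then $|\Gamma(x,w,z)|\le M|x-w||w-z|$. If $w$ lies on the segment $[x,z]$ and $|w'-w|,|z'-z|\le t$, strong monotonicity and Lipschitz continuity of $T$ give
$$
\Gamma(x,w',z')\ge M^{-1}|x-w||w-z|-Ct\,(|x-z|+t).\tag{5}
$$

For the transposed cost $D(z,x)$, the corresponding function is $(T(w)-T(x))\cdot(z-w)$, which obeys the same bounds. Sections 3 and 4 use only these bounds and (3). Their results therefore also hold for the transposed plan, whose conditional mean at $z$ is $\hat S_\varepsilon(T(z))$.

**Lemma 3.** There is a continuous function $a\asymp1$ such that
$$
K(x,z)=a(x)a(z)h^{-d}e^{-\bar D(x,z)/\varepsilon}
$$
satisfies $\int K(x,z)\,d\mu(z)=1$ for all $x\in\Omega$.

*Proof.* A positive continuous kernel $k$ on $\Omega^2$ has positive continuous scalings $a_1,a_2$ making $a_1(x)k(x,z)a_2(z)$ doubly stochastic. They are unique up to $(ta_1,a_2/t)$; see [13]. For the symmetric kernel $k=h^{-d}e^{-\bar D/\varepsilon}$, uniqueness lets us take $a_1=a_2=a$.

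On each cell,
$$
\mu(Q)\ge\iint_{Q^2}K\,d\mu\,d\mu\gtrsim h^{-d}\Big(\int_Qa\,d\mu\Big)^2,
$$
so $\int_Qa\,d\mu\lesssim h^d$. Summing over cells gives $1/a(x)=\int k(x,z)a(z)\,d\mu(z)\lesssim1$. Inserting $a\gtrsim1$ into the same identity gives $a\lesssim1$. ∎

Write $Kf(x)=\int K(x,z)f(z)\,d\mu(z)$ and $b=K\,\mathrm{id}-\mathrm{id}$. Since $K$ is Gaussian, uniformly on $\Omega$,
$$
|b|\lesssim h,\qquad KT-T=Hb+O(h^\alpha).\tag{6}
$$

**Lemma 4.** With $s$ as in Theorem 1, $\int\delta^p|b|^2d\mu\lesssim h^{2s}$.

*Proof.* We compare $K$ with an explicit Gaussian approximation, as in [14]. Set
$$
a_0=(2\pi)^{-d/4}(\det H)^{1/4}\rho^{-1/2},\qquad K_0(x,z)=a_0(x)a_0(z)h^{-d}e^{-\bar D(x,z)/\varepsilon}.
$$
Let $s_0=\min(\alpha,1+\beta)$. The Hölder assumptions show that $K_0(x,z)\rho(z)$ differs from the density of $\mathcal N(x,\varepsilon H(x)^{-1})$ by at most $h^{s_0-1}\mathsf G$. Accounting for the Gaussian mass outside $\Omega$, we get
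$$
\Big|1-\int K_0(x,z)\,d\mu(z)\Big|+\frac1h\Big|\int(z-x)K_0(x,z)\,d\mu(z)\Big|\lesssim \mathsf e(x):=h^{s_0-1}+e^{-c\delta(x)^2/\varepsilon}.
$$

The function $\lambda=\log(a/a_0)$ is bounded. Hence
$$
K-K_0=W(x,z)\big(\lambda(x)+\lambda(z)\big),\qquad W=K_0\int_0^1e^{t(\lambda(x)+\lambda(z))}dt,
$$
where $W$ is symmetric and Gaussian. It follows that
$$
\Big|\int W(x,z)\big(\lambda(x)+\lambda(z)\big)\,d\mu(z)\Big|\lesssim\mathsf e(x).\tag{7}
$$
For any $f$ and any cell, $\iint_{Q^2}(f(x)+f(z))^2d\mu\,d\mu\ge2\mu(Q)\int_Qf^2d\mu$. Therefore
$$
\iint W(x,z)\big(f(x)+f(z)\big)^2d\mu\,d\mu\gtrsim\|f\|^2.\tag{8}
$$

Take $\omega=(\delta+L_1h)^{p/2}$ and $f=\omega\lambda$. Then $|\omega(x)/\omega(z)-1|\le|x-z|/(L_1h)$. Multiply the integral in (7) by $\omega(x)f(x)$ and integrate. By symmetry of $W$,
$$
\tfrac12\iint W\big(f(x)+f(z)\big)^2d\mu\,d\mu\le C\|\omega\mathsf e\|\,\|f\|+\frac C{L_1}\|f\|^2.
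$$
For a large constant $L_1$, (8) gives $\|f\|\lesssim\|\omega\mathsf e\|$. Finally,
$$
|b(x)|\lesssim h\,\mathsf e(x)+h\int\mathsf G\,\big(|\lambda(x)|+|\lambda(z)|\big)\,d\mu(z).
$$
Thus $\|\omega b\|^2\lesssim h^2\|\omega\mathsf e\|^2\lesssim h^{2s_0}+h^{3+p}$. ∎

## 3. A bound valid for every $\varepsilon$

For $g\ge0$ and $\eta\in(0,1]$, let
$$
g^\eta(x)=\max_{w\in\Omega}\big(g(w)-\eta|x-w|\big)
$$
be the least $\eta$-Lipschitz majorant of $g$.

**Lemma 5.** If $g\ge0$ is $1$-Lipschitz, then $\|g^\eta\|\le C_\eta\|g\|$.

*Proof.* Let $w$ attain the maximum. Put $t=g(w)\ge g^\eta(x)$ and $t'=\min(t,\operatorname{diam}\Omega)$. Then $|x-w|\le t'/\eta$. On $\Omega\cap B(w,t'/2)$ we have $g\ge t/2$. This set has volume $\gtrsim t'^d$ and lies in $B(x,2t'/\eta)$. So $g^\eta$ is at most $C_\eta$ times the Hardy–Littlewood maximal function of $g1_\Omega$, and the maximal inequality applies. ∎

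Define
$$
m(x)=\int|z-x|\,\pi_x(dz),\qquad \zeta(x)=\min_i\big(|x-X_i|+m(X_i)\big).
$$
The function $\zeta$ is $1$-Lipschitz and involves the plan only at sample points. It controls $\pi_x$ everywhere.

**Lemma 6.** There are constants $\kappa\in(0,1]$ and $c_1\in(0,1/2]$ such that, for all $x\in\Omega$ and $k\ge1$,
$$
\int|z-x|^k\pi_x(dz)\le C_k\big(h+\zeta^\kappa(x)\big)^k,\qquad
\int e^{c_1|z-x|^2/\varepsilon}\pi_x(dz)\le Ce^{C\zeta^\kappa(x)^2/\varepsilon}.
$$

*Proof.* By (4), $\pi_x\propto e^{-\Gamma(x,w,\cdot)/\varepsilon}\pi_w$ for every $w$. Jensen's inequality gives
$$
\int e^{\Gamma(x,w,z)/\varepsilon}\pi_x(dz)=\Big(\int e^{-\Gamma(x,w,z)/\varepsilon}\pi_w(dz)\Big)^{-1}\le e^{M|x-w|\,m(w)/\varepsilon}.\tag{9}
$$

Let $R\ge R_0:=h+\zeta^\kappa(x)/\kappa$, and take $z_0\in\Omega$ with $R\le|z_0-x|\le2R$. The midpoint $w$ of $x$ and $z_0$ satisfies $\zeta(w)\le\zeta^\kappa(x)+\kappa R\le2\kappa R$. So some sample point satisfies $|X_i-w|+m(X_i)\le2\kappa R$. By (5),
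$$
\Gamma(x,X_i,z)\ge\Big(\frac1{4M}-C\kappa\Big)R^2\qquad\text{for }z\in\Omega\cap B(z_0,\kappa R).
$$
Also $M|x-X_i|\,m(X_i)\le6M\kappa R^2$. For small $\kappa$, (9) at $X_i$ yields $\pi_x(B(z_0,\kappa R))\le e^{-R^2/(8M\varepsilon)}$.

A bounded number of such balls cover the annulus, so
$$
\pi_x\{R\le|z-x|\le2R\}\le Ce^{-R^2/(8M\varepsilon)}.
$$
Summing over $R=2^jR_0$ proves both claims, with $c_1=1/(64M)$. ∎

**Proposition 7.** For every $\varepsilon\in(0,1]$, $\ \mathbb E\|\zeta\|^2+\mathbb E\|m\|^2\lesssim\varepsilon+n^{-2/d}$.

*Proof.* We first recall why $\mathbb EW_2^2(\mu_n,\mu)\lesssim n^{-2/d}$, by the $H^{-1}$ method (compare [1]). Use cells at scale $r=n^{-1/d}$. Let $\mu_Q$ be $\mu$ conditioned on $Q$, and put $\bar\mu=n^{-1}\sum_i\mu_{Q(X_i)}$. Then $W_2(\mu_n,\bar\mu)\le2r$.

The Hölder and Sobolev–Poincaré inequalities give $\|\mu_Q-\mu\|^2_{\dot H^{-1}(\mu)}\lesssim r^{2-d}$. The terms $\mu_{Q(X_i)}-\mu$ are independent and centered, so $\mathbb E\|\bar\mu-\mu\|^2_{\dot H^{-1}(\mu)}\lesssim r^{2-d}/n=r^2$. Peyre's inequality $W_2(\mu,\bar\mu)\le2\|\bar\mu-\mu\|_{\dot H^{-1}(\mu)}$ [15] proves the claim.

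Next we bound the cost of $\pi$, following the block approximation of [3] and the separation of cost and entropy in [10]. Return to cells at scale $h$. Draw $(x,z)$ from a $W_2$-optimal coupling of $\mu_n,\mu_n'$, and resample $x$ from $\mu_n$ conditioned on $Q(x)$. The resulting coupling $\gamma$ has density at most $1/\mu_n(Q(x))$ relative to $\mu_n\otimes\mu_n'$. There are $O(h^{-d})$ cells, so
$$
\int D\,d\gamma\lesssim W_2^2(\mu_n,\mu_n')+\varepsilon,\qquad \mathrm{KL}(\gamma\,|\,\mu_n\otimes\mu_n')\le\log(Ch^{-d}).
$$
The variational formula for entropy gives
$$
\mathrm{KL}(\pi\,|\,\mu_n\otimes\mu_n')\ge-\frac1{2\varepsilon}\int D\,d\pi-\log\iint e^{-D/(2\varepsilon)}d\mu_n\,d\mu_n'.
$$
By Jensen's inequality, the expectation of this logarithm is at most $\log(Ch^d)$. When we compare $\pi$ with $\gamma$, the terms $\log h$ cancel. We obtain $\mathbb E\int D\,d\pi\lesssim\varepsilon+n^{-2/d}$.

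Finally, $\|\zeta\|^2\le2W_2^2(\mu,\mu_n)+2\int|x-z|^2d\pi$. Lemmas 5 and 6 give $\|m\|\lesssim h+\|\zeta\|$. ∎

## 4. The entropic map is close to a kernel smoother

**Proposition 8.** Suppose $N\ge C_0\log n$, with $C_0$ a large constant. For every $(\mu,T)\in\mathcal P(\alpha,0)$ and every fixed $1$-Lipschitz function $f$,
$$
\mathbb E\int\Big|\int f\,d\pi_x-Kf(x)\Big|^2d\mu(x)\lesssim h^{2\alpha}+\frac{h^2}N.
$$
If $T=\mathrm{id}$, the term $h^{2\alpha}$ can be omitted.

*Proof.* Put $\tilde K(x,z)=a(x)a(z)h^{-d}e^{-D(x,z)/\varepsilon}$. By (3), this kernel is Gaussian and
$$
|\tilde K-K|\le h^{\alpha-1}\mathsf G,\qquad (K-\tilde K)\log(K/\tilde K)\le h^{2\alpha-2}\mathsf G.\tag{10}
$$
Every term involving $\alpha$ below comes from (10). All of them vanish when $T=\mathrm{id}$, because then $\tilde K=K$.

Let $\mathcal G$ be the event that $\mu(Q)/2\le\mu_n(Q)\le2\mu(Q)$ for every cell. Define $\mathcal G'$ likewise for $\mu_n'$. By Chernoff's bound, each fails with probability $O(n^{-2})$.

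**Step 1: a flow that carries the marginal errors.** Define
$$
\xi(x)=\int K(x,\cdot)\,d(\mu-\mu_n'),\qquad \xi'(z)=\int K(\cdot,z)\,d(\mu-\mu_n).
$$
The marginals of $K\,\mu_n\otimes\mu_n'$ are $(1-\xi)\mu_n$ and $(1-\xi')\mu_n'$. In particular, $\int\xi\,d\mu_n=\int\xi'\,d\mu_n'$.

We use the random-path construction of finite-energy flows; see [9]. Let $k_*=\lceil1/h\rceil$. For $y\in\Omega$ and an auxiliary point $y'\sim\mu$, put $y_k=y+(k/k_*)(y'-y)$. Define the deterministic functions
$$
\psi_{QQ'}(y)=\sum_{k=0}^{k_*-1}\mathbb P(y_k\in Q,\ y_{k+1}\in Q').
$$
They vanish unless $\operatorname{dist}(Q,Q')\lesssim h$, so only $O(h^{-d})$ pairs occur. Telescoping gives $\sum_{Q'}(\psi_{QQ'}-\psi_{Q'Q})=1_Q-\mu(Q)$. Hence the numbers
$$
J_{QQ'}=\int\psi_{QQ'}\,\xi\,d\mu_n-\int\psi_{QQ'}\,\xi'\,d\mu_n'
$$
satisfy
$$
\sum_{Q'}(J_{QQ'}-J_{Q'Q})=\int_Q\xi\,d\mu_n-\int_Q\xi'\,d\mu_n'.\tag{11}
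$$

We have $\mathbb P(y_k\in Q)\lesssim(1+k)^{-d}$, and this probability is zero unless $k\gtrsim\operatorname{dist}(y,Q)/h$. Thus
$$
0\le\psi_{QQ'}(y)\lesssim\big(1+\operatorname{dist}(y,Q)/h\big)^{1-d}.
$$
Since $2d-2>d$, summing over cells gives $\int\psi_{QQ'}^2\,d\mu_n\lesssim h^d$ on $\mathcal G$.

Condition on the $X_i$, on the event $\mathcal G$. Each of the variables $h^d\xi(X_i)$ and $\int\psi_{QQ'}\xi\,d\mu_n$ has the form $\int g\,d(\mu-\mu_n')$, with
$$
0\le g\lesssim1,\qquad \int g^2d\mu\lesssim h^d.
$$
For the first, $g=h^dK(X_i,\cdot)$. For the second, $g(z)=\int K(x,z)\psi_{QQ'}(x)\,d\mu_n(x)$, and Cauchy–Schwarz gives $g(z)^2\lesssim\int K(x,z)\psi_{QQ'}(x)^2d\mu_n(x)$.

Each variable therefore has second moment $O(h^d/n)$. By Bernstein's inequality, for $t\le1$ it exceeds $th^d$ in absolute value with probability at most $2e^{-ct^2N}$. The same holds with the samples exchanged.

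Fix a small constant $t$, chosen in Step 2, and then take $C_0$ large. A union bound gives an event $\mathcal E\subset\mathcal G\cap\mathcal G'$, with $\mathbb P(\mathcal E^c)\lesssim n^{-2}$, on which all of $|\xi(X_i)|$, $|\xi'(Z_j)|$ and $h^{-d}|J_{QQ'}|$ are at most $2t$. Moreover,
$$
\mathbb E\,1_{\mathcal E}\Big[\int\xi^2d\mu_n+\int\xi'^2d\mu_n'+h^{-d}\sum_{Q,Q'}J_{QQ'}^2\Big]\lesssim\frac1N.\tag{12}
$$
We now work on $\mathcal E$.

**Step 2: an exact competitor.** Let $\sigma_Q,\sigma_Q'$ be $\mu_n,\mu_n'$ conditioned on $Q$, and put $\bar\xi'_Q=\int\xi'd\sigma_Q'$. Let $\Delta$ be the density, relative to $\mu_n\otimes\mu_n'$, of the signed measure
$$
\sum_Q(1_Q\xi\mu_n)\otimes\sigma_Q'
+\sum_Q\sigma_Q\otimes\big(1_Q(\xi'-\bar\xi_Q')\mu_n'\big)
+\sum_{Q,Q'}J_{QQ'}\,\sigma_Q\otimes(\sigma'_{Q'}-\sigma_Q').
$$
Its first marginal is $\xi\mu_n$. By (11), its second marginal is $\xi'\mu_n'$.

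The function $\Delta$ vanishes for $|x-z|>Ch$. For $x\in Q$,
$$
h^d|\Delta(x,z)|\lesssim|\xi(x)|+|\xi'(z)|+|\bar\xi_Q'|+h^{-d}\sum_{Q'}|J_{QQ'}|.\tag{13}
$$
For small $t$ this gives $|\Delta|\le K$. Thus $\gamma=(K+\Delta)\,\mu_n\otimes\mu_n'$ is a coupling of $\mu_n$ and $\mu_n'$.

Let $\Phi(u,v)=u\log(u/v)-u+v$. For a coupling with density $\gamma(x,z)$, set
$$
\mathcal I(\gamma)=\iint\Phi\big(\gamma(x,z),\tilde K(x,z)\big)\,d\mu_n\,d\mu_n'.
$$
On couplings, $\varepsilon\mathcal I$ differs from the entropic objective by a constant. So $\mathcal I(\pi)\le\mathcal I(\gamma)$.

Use $\Phi(u,v)\le(u-v)^2/v$ where $|x-z|\le Ch$, and $\Phi(u,v)\le(u-v)\log(u/v)$ elsewhere. By (10),
$$
\mathcal I(\gamma)\lesssim h^{2\alpha-2}+h^d\iint\Delta^2\,d\mu_n\,d\mu_n'.
$$
By (13), the last term is at most a constant times the bracket in (12).

Let $q_x$ be the probability measure proportional to $\tilde K(x,\cdot)\mu_n'$. A row of $\tilde K$ with mass $v$ contributes $\mathrm{KL}(\pi_x|q_x)+v-1-\log v$ to $\mathcal I(\pi)$, and $v-1-\log v\ge0$. Consequently,
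$$
\mathbb E\,1_{\mathcal E}\int\mathrm{KL}(\pi_x|q_x)\,d\mu_n(x)\lesssim h^{2\alpha-2}+\frac1N.\tag{14}
$$

**Step 3: passing to points outside the sample.** In each cell $Q$, choose a sample point $x_Q$ minimizing $\mathrm{KL}(\pi_{x_Q}|q_{x_Q})$. Let $\mathcal Q(x)$ be the family of cells meeting $\bar B(x,L_2h)$, where $L_2$ is a large constant. Put
$$
\Theta(x)^2=\sum_{Q\in\mathcal Q(x)}\mathrm{KL}(\pi_{x_Q}|q_{x_Q}).
$$
Since $\mu_n(Q)\asymp h^d$,
$$
\|\Theta\|^2\lesssim\int\mathrm{KL}(\pi_x|q_x)\,d\mu_n(x).\tag{15}
$$

We claim that, for every $x\in\Omega$,
$$
q_x\lesssim\sum_{Q\in\mathcal Q(x)}q_{x_Q},\qquad q_{x_Q}\gtrsim\sigma'_{Q(x)}\quad\text{for }Q\in\mathcal Q(x).\tag{16}
$$
The density of $q_x$ relative to $\mu_n'$ is $\asymp h^{-d}e^{-D(x,\cdot)/\varepsilon}$, which gives the second inequality. For the first, it suffices to find, for each $z$, a cell $Q\in\mathcal Q(x)$ with $D(x_Q,z)\le D(x,z)+C\varepsilon$.

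If $|z-x|\le2L_2h$, take $Q=Q(x)$. Otherwise take $Q=Q(w)$, where $w\in[x,z]$ and $|w-x|=L_2h$. By (5), for large $L_2$,
$$
D(x,z)-D(x_Q,z)\ge\Gamma(x,x_Q,z)\ge\Big(\frac{L_2}{2M}-C\Big)h|x-z|\ge0.
$$
This proves (16).

Fix $x$. By (4), there is a positive function $g$ with $\pi_w\propto g^2q_w$ for all $w$. Normalize it so that $\|g\|_{L^2(\sigma'_{Q(x)})}=1$, and put $t_Q=\|g\|_{L^2(q_{x_Q})}$. Squared Hellinger distance is at most relative entropy, so
$$
\|g/t_Q-1\|_{L^2(q_{x_Q})}\le\Theta(x)\qquad\text{for }Q\in\mathcal Q(x).
$$
The second part of (16) gives $|1/t_Q-1|\lesssim\Theta(x)$. If $\Theta(x)$ is below a small constant, it follows that $\|g-1\|_{L^2(q_{x_Q})}\lesssim\Theta(x)$. The first part of (16) then gives $\|g-1\|_{L^2(q_x)}\lesssim\Theta(x)$.

The Hellinger distance between $\pi_x$ and $q_x$ is at most $2\|g-1\|_{L^2(q_x)}$, and also at most $\sqrt2$. In all cases it is therefore $O(\min(1,\Theta(x)))$. By Cauchy–Schwarz applied to $f-f(x)$, and Lemma 6,
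$$
\Big|\int f\,d(\pi_x-q_x)\Big|\lesssim\min(1,\Theta(x))\,\big(h+\zeta^\kappa(x)\big).\tag{17}
$$

It remains to control $\zeta^\kappa$. We have $\int e^{c|z-w|^2/\varepsilon}q_w(dz)\lesssim1$. The variational formula for entropy gives $m(w)^2\lesssim\varepsilon(1+\mathrm{KL}(\pi_w|q_w))$. Taking $w=x_{Q(x)}$ shows that $\zeta\le C_1h(1+\Theta)$.

Thus $\zeta_1=(\zeta-C_1h)_+$ is $1$-Lipschitz and at most $C_1h\Theta$. Also $\zeta^\kappa\le C_1h+\zeta_1^\kappa$. Lemma 5 and (17) give
$$
\int\Big|\int f\,d(\pi_x-q_x)\Big|^2d\mu(x)\lesssim h^2\|\Theta\|^2+\|\zeta_1^\kappa\|^2\lesssim h^2\|\Theta\|^2.\tag{18}
$$

**Step 4: replacing $q_x$ by $K$.** By (10), the mass of $\tilde K(x,\cdot)\mu_n'$ is $1-\xi(x)+O(h^{\alpha-1})$. Also $|\int(f-f(x))\,dq_x|\lesssim h$. Using (10) again,
$$
\Big|\int f\,dq_x-Kf(x)\Big|\lesssim h^\alpha+h|\xi(x)|+\Big|\int(f-f(x))K(x,\cdot)\,d(\mu_n'-\mu)\Big|.
$$
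The last two terms come from centered empirical averages and have second moments $O(h^2/N)$. Combine this with (14), (15) and (18). The event $\mathcal E^c$ contributes $O(n^{-2})$, which is $O(h^2/N)$. ∎

## 5. The upper bounds

**Upper bounds in Theorem 1.** Apply Proposition 8 to the coordinates of $T$, and use (6) and Lemma 4. This proves (1).

If $s>1$, the choice $\varepsilon=n^{-2/(2s-2+d)}$ makes $N$ a positive power of $n$. Then (1) applies and gives $\tau_n(s)$. If $s=1$, use $|\hat T_\varepsilon-T|\le Mm$ and Proposition 7. ∎

**Upper bound in Theorem 2.** Put
$$
e_1=\hat T_\varepsilon-KT,\qquad e_2=\hat S_\varepsilon\circ T-K\,\mathrm{id}.
$$
The plan and its transpose have the same symmetric kernel $K$. Applying Proposition 8 to both gives $\mathbb E(\|e_1\|^2+\|e_2\|^2)\lesssim\tau_n(\alpha)$.

The map $\hat S_\varepsilon$ is the gradient of a convex function on $\mathbb R^d$. With $A=A_{U_k}(x)$, the map
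$$
y\mapsto A^{-1}\big(y-\hat T_\varepsilon(x)\big)+\hat S_\varepsilon(y)-x
$$
is therefore the gradient of an $M^{-1}$-strongly convex function. So (2) has a unique solution. Its distance from $T(x)$ is at most $M^2$ times the norm of the residual of (2) at $y=T(x)$. By (6), that residual is
$$
T-\hat T_\varepsilon+A(\hat S_\varepsilon\circ T-\mathrm{id})=-e_1+Ae_2+(A-H)b+O(h^\alpha).
$$
Since $|b|\lesssim h$,
$$
\|U_{k+1}-T\|\lesssim\|e_1\|+\|e_2\|+h^\alpha+h\|A_{U_k}-H\|.
$$

Let $r=Lh\le1$. The set $\Omega\cap B(x,r)$ contains a ball of radius $cr$. So the slope of a least-squares fit on it is at most $C/r$ times the root mean square of the function being fitted. Apply this to $z\mapsto U(z)-T(x)-H(x)(z-x)$. The projection fixes $H(x)$ and is nonexpansive. Integrating in $x$ gives
$$
\|A_U-H\|\lesssim r^{\alpha-1}+\|U-T\|/r.
$$
Hence, with $C$ independent of $L$,
$$
\|U_{k+1}-T\|\le C\big(\|e_1\|+\|e_2\|+Lh^\alpha\big)+\frac CL\|U_k-T\|.
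$$
Take $L\ge2C$ and iterate $\lceil\log_2n\rceil$ times. Since $\|U_0-T\|\lesssim1$, we get $\|\tilde T_\varepsilon-T\|\lesssim\|e_1\|+\|e_2\|+h^\alpha+1/n$. ∎

## 6. The lower bounds

Fix a ball $B(x_*,3\delta_0)\subset\Omega$. Put $B_0=B(x_*,\delta_0)$ and $B_1=B(x_*,2\delta_0)$. On $B_1$ we have $\delta\ge\delta_0$.

### All estimators

We recall the construction of [8], to confirm that it applies to our classes and losses. Let $\mu$ be uniform and $r=n^{-1/(2\alpha-2+d)}$. Choose $\asymp r^{-d}$ disjoint balls $B(x_k,r)\subset B_0$ and a nonzero $\chi\in C_c^\infty(B(0,1))$. For $\theta_k\in\{0,1\}$, set
$$
\varphi_\theta(x)=\tfrac12|x|^2+t\,r^{\alpha+1}\sum_k\theta_k\,\chi\big((x-x_k)/r\big).
$$
For a small constant $t$, these pairs lie in $\mathcal P(\alpha,\beta)$. Each map preserves every ball, and the target density is $1+O(tr^{\alpha-1})$.

Changing one $\theta_k$ changes $\nu$ by $O(t^2r^{2\alpha-2+d})=O(t^2/n)$ in squared Hellinger distance. It changes $T$ on that ball by $\asymp t^2r^{2\alpha+d}$ in squared $L^2$ norm. Assouad's lemma [19] gives $\sup_{\mathcal P(\alpha,\beta)}\mathcal R_p\gtrsim r^{2\alpha}=\tau_n(\alpha)$ for every estimator. Together with Section 5, this completes Theorem 2.

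### The entropic map

From now on $T=\mathrm{id}$. Put
$$
U=\hat T_\varepsilon-\mathrm{id},\qquad \mathcal L=\mathbb E\int_{B_1}|U|^2dx\lesssim\mathcal R_p(\hat T_\varepsilon).
$$
We treat small, large and intermediate $\varepsilon$ in turn.

**Lemma 9.** Let $\mu$ be uniform and fix $N_0$. If $N\le N_0$, then $\mathcal L\ge c(N_0)\,n^{-2/d}$.

*Proof.* Let $R=An^{-1/d}$, with $A$ a constant large enough that $R/h$ is large. A ball $B(x_0,2R)\subset B_1$ contains no $Z_j$ with probability at least $c(A)>0$.

The covariance of $\pi_x$ is $\varepsilon\nabla\hat T_\varepsilon(x)$. So on this event, for $x\in B(x_0,R)$,
$$
R^2\le\int|z-x|^2\pi_x(dz)=|U(x)|^2+\varepsilon\big(d+\operatorname{div}U(x)\big).
$$
Let $\chi$ be a fixed cutoff rescaled to $B(x_0,R)$. Multiply by $\chi^2$ and integrate by parts:
$$
2\int\chi^2|U|^2\ge(R^2-d\varepsilon)\int\chi^2-\varepsilon^2\int|\nabla\chi|^2\gtrsim R^{d+2}.
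$$
Take expectations and sum over $\asymp R^{-d}$ disjoint balls. ∎

**Lemma 10.** Let $\mu$ be uniform. If $h\ge C_2n^{-1/(d+1+p)}$ with $C_2$ large, then $\mathcal R_p(\hat T_\varepsilon)\gtrsim h^{3+p}$.

*Proof.* Let $y$ be a boundary point nearest to $x$, and let $\mathbf n$ be the inward unit normal of a supporting hyperplane at $y$. Then $\mathbf n\cdot(z-y)\ge0$ on $\Omega$.

The set $\Omega\cap B(x,h)$ contains a ball of radius $ch$, and $K(x,\cdot)\gtrsim h^{-d}$ there. Hence, for a small constant $c_3$,
$$
\mathbf n\cdot b(x)\ge\int\mathbf n\cdot(z-y)K(x,z)\,d\mu(z)-\delta(x)\ge c_3h-\delta(x).
$$
The strip $\{c_3h/4\le\delta\le c_3h/2\}$ has volume $\gtrsim h$. Indeed, $\delta$ is $1$-Lipschitz, so every line through $B_0$ meets the strip in length $\gtrsim h$. Thus $\int\delta^p|b|^2d\mu\gtrsim h^{3+p}$.

Proposition 8 with $T=\mathrm{id}$ now gives $\mathcal R_p\ge ch^{3+p}-Ch^{2-d}/n$. The first term dominates when $C_2$ is large. ∎

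**Lemma 11.** There are constants $\theta_0\in(0,1/3]$ and $N_0$ with the following property. Suppose $N\ge N_0$, $h\le n^{-1/(2d)}$, and $\rho(x)\propto1+\theta\cos(x_1/h)$ with $0\le\theta\le\theta_0$. Then
$$
\mathcal L\gtrsim h^2(\theta^2+1/N).
$$

*Proof.* Let $G$ be the density of $\mathcal N(0,\varepsilon I)$. Define $F$ on $\mathbb R^d$ by $e^{F(x)}=\int G(x-z)V(z)\,d\mu_n'(z)$. Then $U=\varepsilon\nabla F$ and $\pi_x(dz)=e^{-F(x)}G(x-z)V(z)\,\mu_n'(dz)$. The column constraint reads
$$
1/V(z)=\int G(x-z)e^{-F(x)}d\mu_n(x)\qquad\text{for }z\in\{Z_1,\dots,Z_n\}.\tag{19}
$$

Draw $x_0$ uniformly from $B_0$, independently of the data. Put $\ell(x)=|x-x_0|/h$ and $\mathcal B=B(x_0,h\log N)$. For large $n$, $\mathcal B\subset B_1$. With $\hat\rho=G*\mu_n$ and $c_2=c_1/16$, define
$$
\Lambda=\int_{\mathcal B}\frac{G(x_0-z)}{\hat\rho(z)}\,d\mu_n'(z),\qquad
\Psi^2=h^{-d}\int_\Omega e^{-c_2\ell^2}|F-F(x_0)|^2dx.
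$$
We will show that $\Psi$ controls $|\Lambda-1|$, and that the explicit statistic $\Lambda$ is often far from $1$.

*Step 1: three likely events.* Let $r=n^{-1/d}\le h$ and $k(x)=\#\{i:|X_i-x|\le r\}$. Then $\mathbb Ek(x)^2\lesssim1$. For $\eta\le\kappa$, consider
$$
E_1=\{\zeta^\eta(x_0)\le Ah\},\quad
E_2=\{\hat\rho\ge c\text{ on }\mathcal B\},\quad
E_3=\Big\{h^{-d}\!\int_\Omega e^{-c_2\ell^2}k^2dx\le A^2\Big\}.
$$
On $E_1$ we have $\zeta^\kappa\le\zeta^\eta\le h(A+\eta\ell)$. Lemma 6 gives $h|\nabla F|\le C(1+A+\eta\ell)$ on $\Omega$, with $C$ independent of $\eta$ and $A$. Fix $\eta$ with $C\eta\le c_1/8$.

Next fix $A$ so that $E_1$ and $E_3$ each fail with probability at most $1/20$. This is possible by Markov's inequality, using Lemma 5 and Proposition 7 for $E_1$. Constants may now depend on $A$.

The event $E_2$ holds if each cell meeting $\mathcal B$ has $\mu_n(Q)\ge\mu(Q)/2$. It therefore fails with probability $O((\log N)^de^{-cN})$, which is at most $1/20$ for large $N_0$.

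Since $d\ge3$, the tensor $\nabla^dF(x)$ is $\varepsilon^{-d}$ times the $d$-th cumulant of $\pi_x$. On $E_1$, Lemma 6 and the gradient bound thus give, throughout $\Omega$,
$$
|F-F(x_0)|\le C+\tfrac14c_1\ell^2,\qquad h^d|\nabla^dF|\lesssim(1+\ell)^d,\qquad\int e^{c_1\ell^2}d\pi_{x_0}\lesssim1.\tag{20}
$$
On $E_3$, Fubini and Cauchy–Schwarz give, for every $g\ge0$,
$$
\begin{aligned}
h^{-d}\int e^{-2c_2\ell(x)^2}\Big(r^{-d}\!\int_{\Omega\cap B(x,r)}g\Big)d\mu_n(x)
&\lesssim h^{-d}\int_\Omega e^{-c_2\ell^2}gk\,dx\\
&\lesssim\Big(h^{-d}\int_\Omega e^{-c_2\ell^2}g^2dx\Big)^{1/2}.
\end{aligned}\tag{21}
$$
Taking $g=1$ shows that $h^{-d}\int e^{-2c_2\ell^2}d\mu_n\lesssim1$. In particular, $\hat\rho\lesssim1$ on $B(x_0,h)$.

*Step 2: an upper bound for $|\Lambda-1|$.* Work on $E=E_1\cap E_2\cap E_3$. By (19),
$$
\Lambda-\pi_{x_0}(\mathcal B)=\int_{\mathcal B}\frac1{\hat\rho(z)}\int G(x-z)\big(e^{F(x_0)-F(x)}-1\big)\,d\mu_n(x)\,\pi_{x_0}(dz).
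$$
The last bound in (20) implies
$$
\pi_{x_0}(\mathcal B^c)\lesssim1/N,\qquad \int G(x-z)\,\pi_{x_0}(dz)\lesssim h^{-d}e^{-c_1\ell(x)^2/2}.
$$
Using $|e^t-1|\le|t|e^{|t|}$ and the first bound in (20), we obtain
$$
|\Lambda-1|\lesssim\frac1N+h^{-d}\int e^{-4c_2\ell^2}|F-F(x_0)|\,d\mu_n.
$$

For a polynomial of degree less than $d$, the value at $x$ is bounded by a constant times its mean absolute value on $\Omega\cap B(x,r)$. This holds because that set contains a ball of radius $cr$. Apply it to the Taylor polynomial of $F-F(x_0)$ at $x$. Since $(r/h)^d=1/N$, (20) gives
$$
|F(x)-F(x_0)|\lesssim r^{-d}\int_{\Omega\cap B(x,r)}|F-F(x_0)|+\frac{(1+\ell(x))^d}N.
$$
Together with (21), this proves
$$
|\Lambda-1|\lesssim\Psi+1/N\qquad\text{on }E.\tag{22}
$$

*Step 3: a lower bound for $|\Lambda-1|$.* We claim that
$$
\mathbb P\big(E\cap\{|\Lambda-1|\ge c(\theta+N^{-1/2})\}\big)\ge1/3.\tag{23}
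$$
Condition on $x_0$ and the $X_i$. Then $\Lambda=\int g\,d\mu_n'$ with $g=1_{\mathcal B}\,G(x_0-\cdot)/\hat\rho$. On $E_2\cap E_3$,
$$
0\le g\lesssim h^{-d},\qquad \int g\,d\mu\lesssim1,\qquad \int g^2d\mu\asymp h^{-d}.
$$
As $h$ is small, the conditional variance of $\Lambda$ is $\asymp1/N$.

First suppose $\theta\ge A'N^{-1/2}$, with $A'$ a large constant. Let
$$
\bar\Lambda=\int_{\mathcal B}G(x_0-z)\frac{\rho(z)}{(G*\mu)(z)}\,dz.
$$
Since $\operatorname{Var}\hat\rho(z)\lesssim1/N$, we have $\mathbb E\,1_{E_2\cap E_3}|\Lambda-\bar\Lambda|\lesssim N^{-1/2}$.

Convolution with $G$ multiplies $\cos(x_1/h)$ by $e^{-1/2}$. The Gaussian tails outside $\Omega$ and outside $\mathcal B$ contribute $O(1/N)$. Therefore
$$
\bar\Lambda=1+\theta\,e^{-1/2}(1-e^{-1/2})\cos(x_{0,1}/h)+O(\theta^2+1/N).
$$
For small $h$, the cosine has absolute value at least $1/2$ with probability at least $3/5$. In that case $|\bar\Lambda-1|\ge\theta/10$, provided $\theta_0$ is small. For large $A'$, Markov's inequality gives $\mathbb P(E\cap\{|\Lambda-\bar\Lambda|>\theta/20\})\le1/20$. This proves (23) in the first case.

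Now suppose $\theta<A'N^{-1/2}$. On $E_2\cap E_3$, the Berry–Esseen theorem bounds the conditional probability of $|\Lambda-1|\le tN^{-1/2}$ by $C(t+N^{-1/2})$, whatever the conditional mean. This is at most $1/2$ for small $t$ and large $N_0$. Again (23) follows.

*Step 4: conclusion.* For large $N_0$, (22) and (23) give $\mathbb E\Psi^2\gtrsim\theta^2+1/N$.

When $|x-x_0|<\delta_0$, write $F(x)-F(x_0)$ as an integral along the segment, which lies in $B_1$. For the other $x\in\Omega$, use $|\nabla F|\lesssim h^{-2}$. This gives
$$
\int_{B_0}\Psi^2dx_0\lesssim h^2\int_{B_1}|\nabla F|^2dx+h^{-d-4}e^{-c_2\delta_0^2/h^2}.
$$
The last term is $o(1/n)$ because $h\le n^{-1/(2d)}$. Since $\nabla F=U/h^2$, taking expectations proves the lemma. ∎

**Lower bounds in Theorem 1.** Take $N_0$ from Lemma 11. Since $d\ge3$, we have $C_2n^{-1/(d+1+p)}\le n^{-1/(2d)}$ for large $n$.

If $N\le N_0$, Lemma 9 gives risk $\gtrsim n^{-2/d}$ for uniform $\mu$. If $h\ge n^{-1/(2d)}$, Lemma 10 gives risk $\gtrsim h^4\ge n^{-2/d}$ for uniform $\mu$. Both suffice, because $\tau_n$ is decreasing and $\tau_n(1)=n^{-2/d}$.

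In the remaining range, Lemma 11 applies. For uniform $\mu$ it gives $\mathcal R_p\gtrsim h^{2-d}/n$. Use this when $h\le C_2n^{-1/(d+1+p)}$, and Lemma 10 otherwise. In both cases,
$$
\mathcal R_p(\hat T_\varepsilon)\gtrsim n^{-(3+p)/(d+1+p)}=\tau_n\big((3+p)/2\big).
$$

With $\theta=\theta_0h^\beta$, the pair in Lemma 11 belongs to $\mathcal P(\alpha,\beta)$. Hence
$$
\sup_{\mathcal P(\alpha,\beta)}\mathcal R_p(\hat T_\varepsilon)\gtrsim h^{2+2\beta}+h^{2-d}/n\gtrsim\tau_n(1+\beta).
$$
Together with the lower bound $\tau_n(\alpha)$ for all estimators, these bounds give $\tau_n(s)$. ∎
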